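\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newcommand{\reptitle}{}
\newtheorem*{repinner}{\reptitle}
\newenvironment{reptheorem}[1]{\renewcommand{\reptitle}{Theorem \ref{#1}}\begin{repinner}}{\end{repinner}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\til}{\widetilde}
\newcommand{\la}{\lambda}
\newcommand{\bd}{\partial\til M}
\newcommand{\slow}{E^u_{\mathrm{slow}}}
\newcommand{\fast}{E^u_{\mathrm{fast}}}

\begin{document}

\title{Slow Distributions, Spheres at Infinity and Global Rigidity}
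\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C24, 37D40; Secondary 53C17, 37D30}

\begin{abstract}
Connell, Nguyen and Spatzier asked whether a hyperbolic flow is algebraic when its slow unstable distribution is smooth along unstable leaves. They obtained local rigidity near quaternionic and octonionic hyperbolic metrics. We prove a global theorem for geodesic flows, and it needs only one derivative. A closed negatively curved manifold whose slow distribution is uniformly $C^1$ along unstable leaves is locally symmetric, provided that its dimension is $4$ or is not divisible by $4$, or that it is strictly $\frac19$-pinched, or that the splitting is bunched. We show that the fast leaves close up to spheres at infinity, and that three points on such a sphere force the unstable Jacobian to grow at a constant rate. The recent solution of Katok's entropy conjecture then applies. For general Anosov flows we show that the answer to the question is negative.
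\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The invariant distributions of a hyperbolic flow are usually no better than H\"older continuous, and additional regularity tends to reveal an algebraic origin. The model result is due to Benoist, Foulon and Labourie \cite{BFL}, who completed work of Kanai \cite{Kanai} and of Feres and Katok \cite{FK}. It says that a closed negatively curved manifold with $C^\infty$ stable and unstable distributions has the geodesic flow of a locally symmetric space. One derivative is not enough here, since these distributions are $C^1$ for every strictly $\frac14$-pinched metric \cite{HP}.

Complex, quaternionic and octonionic hyperbolic manifolds carry a finer structure. Their unstable bundle has a dominated splitting $E^u=\slow\oplus\fast$, and the slow part defines a Carnot--Carath\'eodory metric on each horosphere. The splitting persists under perturbation. The fast part is always smooth along unstable leaves, but the slow part need not be.

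Connell, Nguyen and Spatzier \cite{CNS} discovered that smoothness of $\slow$ along leaves produces resonances among the Lyapunov exponents. Combining this with work of Butler \cite{Butler}, they proved that a quaternionic or octonionic hyperbolic metric is locally rigid among metrics whose slow distribution is smooth along leaves and $C^1$ close to the symmetric one \cite[Theorem 1.9]{CNS}. Their method uses that the graded automorphisms of the relevant Carnot groups are homotheties. It therefore does not reach complex hyperbolic metrics, or metrics far from a symmetric one. In \cite[Questions 1.8]{CNS} they asked which systems have a leafwise smooth slow distribution, and whether smoothness together with complete nonintegrability forces a system to be algebraic. This paper addresses both questions.

\subsection{Differentiable Slow Distributions}

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature, and $\varphi_t$ is its geodesic flow on $SM$. Consider a continuous invariant splitting $E^u=\slow\oplus\fast$ into bundles of ranks $a,b\ge1$. Let $\la_t^-\le\la_t^+$ be the least and greatest expansion of $D\varphi_t$ on $\slow$, and let $\mu^-_t\le\mu^+_t$ be the same quantities for $\fast$. These are functions on $SM$. The splitting is \emph{dominated} if $\la_T^+<\mu_T^-$ for some $T>0$. We call it \emph{bunched} if, in addition, for some $T>0$,
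\begin{equation}\label{eq:bunch}
\mu_T^+<\mu_T^-\,\la_T^- .
\end{equation}
This only limits the spread of the fast rates. It is automatic when $b=1$, and it holds near the symmetric metrics.

As in \cite{CNS}, a distribution is \emph{uniformly $C^1$ along unstable leaves} if its first derivatives along these leaves exist and are continuous on $SM$.

\begin{theorem}[Global Rigidity]\label{thm:main}
Suppose that the geodesic flow of $M$ has a dominated splitting $E^u=\slow\oplus\fast$, and that $\slow$ is uniformly $C^1$ along unstable leaves. Assume one of the following:
\begin{enumerate}
\item[(a)] $\dim M=4$, or $\dim M$ is not divisible by $4$;
\item[(b)] the sectional curvatures of $M$ lie in $(-9,-1]$;
\item[(c)] one of the two bundles has rank one;
\item[(d)] the splitting is bunched.
\end{enumerate}
Then $M$ is locally symmetric. Up to scale, it is complex, quaternionic or octonionic hyperbolic.
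\end{theorem}

No symmetric metric on $M$ is assumed to exist, and nonintegrability of $\slow$ is not assumed either. Already the local consequence strengthens \cite[Theorem 1.9]{CNS}. It includes the complex hyperbolic case, uses one derivative, and asks for no $C^1$ closeness of the distributions.

\begin{corollary}\label{cor:local}
Let $(M,g_0)$ be complex, quaternionic or octonionic hyperbolic. Every metric $g$ in a $C^2$ neighborhood of $g_0$ has a dominated splitting. Its slow distribution is uniformly $C^1$ along unstable leaves if and only if $g$ is isometric to a multiple of $g_0$.
\end{corollary}

Theorem \ref{thm:main} leaves one case open. It is the case where $\dim M\ge8$ is divisible by $4$, both bundles have rank at least two, and neither (b) nor (d) holds.

\subsection{Spheres at Infinity and Resonance}

The core of the paper is the next theorem. For $v\in S\til M$ we write $v^-,v^+\in\bd$ for the endpoints of its geodesic.

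\begin{theorem}[Structure Theorem]\label{thm:structure}
Let $E^u=\slow\oplus\fast$ be a bunched splitting. Then $\slow$ is uniformly $C^1$ along unstable leaves if and only if $\fast$ is a $C^1$ subbundle of $TSM$. In this case:
\begin{enumerate}
\item There is an invariant family of topological $b$-spheres in $\bd$, with exactly one sphere through any two distinct points. The forward endpoints of the fast unstable leaf of $v$ are the points, other than $v^-$, of the sphere through $v^-$ and $v^+$.
\item There are $\chi>0$ and $C\geq1$ such that, for all $t\in\R$ and all unit vectors $z\in\fast$,
\[
C^{-1}\le e^{-2\chi t}\,|D\varphi_tz|\le C,\qquad C^{-1}\le e^{-a\chi t}\,\bigl|\det (D\varphi_t|_{\slow})\bigr|\le C .
\]
\item The Liouville measure has maximal entropy.
\end{enumerate}
\end{theorem}

To pass from (3) to local symmetry we use the solution of Katok's entropy conjecture, which is at present a preprint.

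\begin{theorem}[\cite{OAI}]\label{thm:katok}
A closed connected negatively curved manifold of dimension at least three is locally symmetric if and only if its Liouville measure has maximal entropy.
\end{theorem}

Near complex hyperbolic metrics this had been proved by Humbert \cite{Humbert}. Theorem \ref{thm:katok} enters only in the last line of the proof of Theorem \ref{thm:main}. Without it, we obtain the conclusions of Theorem \ref{thm:structure} in each of the cases (a)--(d).

Here is the plan of the proof. Symplectic duality turns one derivative of the slow unstable bundle along leaves into one derivative of the fast stable bundle in all directions. The fast stable and fast unstable bundles are then jointly integrable, and a topological argument closes their leaves up into spheres. Each pair of points on a sphere $\Sigma$ defines a symplectic form on the tangent space at $\Sigma$ to the space of spheres. Reversing the geodesic changes the sign of this form. Comparing the three forms given by three points shows that the Levi form of the slow distribution is nondegenerate, and it determines the cross ratio along circles in $\Sigma$. This gives (2).

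Several ingredients have precedents. The use of Levi forms to obtain resonances comes from \cite{CNS}. Invariant tensors are shown to vanish by comparing rates, as in \cite{Kanai,FK}, and the symplectic description of the cross ratio is Otal's \cite{Otal}. Lemma \ref{lem:affine} is a $C^1$ version of the curvature identity for symplectic fibrations \cite{GLS}, and the nondegeneracy that we prove is Weinstein's fatness \cite{Weinstein}. Hamenst\"adt \cite{Ham} and Bourdon \cite{Bourdon} studied related structures at infinity under an upper curvature bound.

\subsection{Nonalgebraic Flows}

Outside the class of geodesic flows, smoothness and complete nonintegrability are not sufficient.

\begin{theorem}\label{thm:example}
Let $M$ be complex, quaternionic or octonionic hyperbolic. There are $C^\infty$ Anosov flows, arbitrarily $C^\infty$ close to the geodesic flow, whose slow unstable distribution is uniformly $C^\infty$ and bracket generating along unstable leaves, and which are not $C^1$ orbit equivalent to any volume preserving flow.
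\end{theorem}

Algebraic Anosov flows preserve volume, so this answers the last of \cite[Questions 1.8]{CNS} in the negative. It also shows that \cite[Theorem 1.7]{CNS}, which concerns general flows, needs a hypothesis on the stable side. The results of \cite{CNS} on metrics are not affected.

\section{Background}

\subsection{Dynamics: Dominated Splittings}\label{sub:dom}

Let $X$ be the generator of $\varphi_t$, let $\alpha$ be the contact form, and put $\omega=d\alpha$. Then $\ker\alpha=E^u\oplus E^s$, and both summands are Lagrangian. Fix a dominated splitting, and abbreviate
\[
L^u=\slow,\qquad F^u=\fast .
\]
The flip $\sigma(v)=-v$ reverses the flow and satisfies $\sigma^*\omega=-\omega$. Put $L^s=D\sigma(L^u)$ and $F^s=D\sigma(F^u)$.

The $\omega$-annihilators of $F^u$ and $L^u$ in $E^s$ also form a dominated splitting of $E^s$ for the reversed flow. A dominated splitting with given ranks is unique, so these annihilators are $L^s$ and $F^s$. Thus $\omega$ pairs $L^u$ with $L^s$ and $F^u$ with $F^s$, and all other pairings between the four bundles vanish.

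We use a continuous metric for which the four bundles are orthogonal and the two pairings are isometric. Then $D\varphi_t$ multiplies lengths in $L^s$ by factors between $1/\la_t^+$ and $1/\la_t^-$, and similarly for $F^s$. By submultiplicativity, $\la_t^+/\mu_t^-$ tends to zero exponentially and uniformly as $t\to+\infty$. For a bunched splitting the same holds for $\mu_t^+/(\mu_t^-\la_t^-)$. In particular the definitions do not depend on the metric. We fix $T$ so large that $1<\la_T^-$ and $\la_T^+<\mu_T^-$, and that \eqref{eq:bunch} holds in the bunched case.

We will use the following observation repeatedly. A continuous flow invariant multilinear form vanishes on a tuple of vectors if the product of the lengths of their images tends to zero, in forward or in backward time.

We also need the theory of strong unstable manifolds \cite{HPS}. The bundle $F^u$ is uniformly $C^\infty$ along the unstable leaves $W^u$. It is tangent to a foliation $W^{uu}$ whose leaves are diffeomorphic to $\R^b$. Inside $W^u(v)$, both the local and the global leaf $W^{uu}(v)$ are characterized by the rate of approach to the orbit of $v$ in backward time. Consequently:
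\begin{equation}\label{eq:plaque}
\text{points of one $W^{uu}$ leaf which are close in $W^u$ lie in one plaque of $W^{uu}$.}
\end{equation}
The required closeness is uniform. Hence $W^{uu}(v)$ is properly embedded in $W^u(v)$.

\subsection{Geometry: The Space of Geodesics}

Let $\Gamma=\pi_1(M)$, and let $\mc O$ be the orbit space of the geodesic flow on $S\til M$. It is a smooth manifold. The map $v\mapsto(v^-,v^+)$ identifies it homeomorphically with the set of pairs $(x,\xi)$ of distinct points of $\bd$.

The form $\omega$ and all the invariant bundles descend to $\mc O$. The flip becomes $\sigma(x,\xi)=(\xi,x)$. The point $x$ is constant on unstable leaves, and $\xi$ is constant on stable leaves. A continuous $\Gamma$-invariant tensor on $\mc O$ is the same thing as a continuous flow invariant tensor on $\ker\alpha$ over $SM$.

Let $(x|\xi)_p$ be the Gromov product based at $p\in\til M$. It is continuous off the diagonal and tends to $+\infty$ at the diagonal. The cross ratio
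\[
[x_0,x_1;\xi_0,\xi_1]=(x_0|\xi_0)_p+(x_1|\xi_1)_p-(x_0|\xi_1)_p-(x_1|\xi_0)_p
\]
does not depend on $p$. If $R(s,s')=(x(s),\xi(s'))$ is a $C^1$ map from $[0,1]^2$ to $\mc O$, then
\begin{equation}\label{eq:otal}
\int R^*\omega=\pm2\,[x(0),x(1);\xi(0),\xi(1)],
\end{equation}
with a universal sign \cite{Otal}. Indeed, both sides measure the time gap left by lifting the boundary of the square to a path in $S\til M$ tangent to $\ker\alpha$.

For $v\in S_p\til M$ and $y\in\bd\setminus\{v^-,v^+\}$, put $\tau(v,y)=(v^+|y)_p-(v^-|y)_p$. Then
\begin{equation}\label{eq:tau}
\tau(\varphi_tv,y)=\tau(v,y)-t,\qquad \tau(v,y')-\tau(v,y)=[v^-,v^+;y,y'] .
\end{equation}
Since $\tau(v,y)\to\pm\infty$ as $y\to v^\pm$, the set $\{\tau=0\}$ is compact modulo $\Gamma$.

\section{Regularity of the Fast Distribution}

In this section we prove the first assertion of Theorem \ref{thm:structure}.

\begin{proposition}\label{prop:C1}
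For a bunched splitting, $L^u$ is uniformly $C^1$ along $W^u$ if and only if $F^u$ and $F^s$ are $C^1$ subbundles of $TSM$.
\end{proposition}

\begin{proof}
The flip exchanges $F^u$ and $F^s$, so it suffices to consider $F^s$. If $F^s$ is $C^1$, then its annihilator $L^u$ in $E^u=TW^u$ is uniformly $C^1$ along $W^u$.

Conversely, suppose that $L^u$ is uniformly $C^1$ along $W^u$. Then so is its $\omega$-orthogonal in $\ker\alpha$, which is $E^u\oplus F^s$. So is the complement $F_0$ of $E^u$ in this bundle which is orthogonal for the Sasaki metric. We give $F_0$ the norm of $F^s$, by projecting along $E^u$.

Let $f=\varphi_T$. Put $U=Df|_{E^u}$, and write $Df|_{F_0}=P+K$, where $P$ has values in $F_0$ and $K$ has values in $E^u$. The bundle maps $U,P,K$ are uniformly $C^1$ along $W^u$, and
\[
\|U\|=\mu_T^+,\qquad \|U^{-1}\|=1/\la_T^-,\qquad \|P\|=1/\mu_T^- .
\]
The bundle $F^s$ is the graph of a continuous map $h:F_0\to E^u$. Invariance says that $h_{fv}P_v=K_v+U_vh_v$, and iterating this gives
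\[
h_v=-\sum_{k\ge0}U_v^{-1}\cdots U_{f^kv}^{-1}\,K_{f^kv}\,P_{f^{k-1}v}\cdots P_v .
\]
Differentiating along $W^u$ a factor based at $f^jv$ costs at most $C\|Df^j|_{E^u}\|$. Hence the derivative of the $k$th term is bounded by
\[
C(k+1)\prod_{i<k}\frac{\mu_T^+}{\la_T^-\mu_T^-}(f^iv).
\]
By \eqref{eq:bunch} these bounds are uniformly summable. So $F^s$ is uniformly $C^1$ along $W^u$.

The bundle $F^s$ is also uniformly $C^1$ along weak stable leaves, by Section \ref{sub:dom} and flow invariance. A function with continuous derivatives along two transverse foliations with uniformly $C^1$ leaves is $C^1$. This is the elementary case of Journ\'e's lemma \cite{Journe}: one joins nearby points by a path with one leg in each foliation.
\end{proof}

\section{Spheres at Infinity}\label{sec:spheres}

In this section and the next, we assume that the splitting is bunched and that $F^u$ and $F^s$ are $C^1$. We work in $\mc O$, and write $\mc F^u,\mc F^s$ for the $C^1$ foliations tangent to these bundles. Put
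\[
G=F^u\oplus F^s,\qquad L=L^u\oplus L^s .
\]
The bundle $L$ is the $\omega$-orthogonal of $G$, so it is also $C^1$.

\subsection{Joint Integrability}

\begin{lemma}\label{lem:frob}
The distribution $G$ is tangent to a $C^1$ foliation $\mc G$.
\end{lemma}

\begin{proof}
Let $Z,Z'$ be local $C^1$ sections of $F^u,F^s$, and let $e\in L$. The number $\omega([Z,Z'],e)$ is tensorial, continuous and invariant. If $e\in L^s$, the flow multiplies the product of the three lengths by at most $\mu_t^+/(\mu_t^-\la_t^-)$, which tends to zero. So the number vanishes. By the flip it also vanishes for $e\in L^u$. Hence $[Z,Z']\in G$. Since $F^u$ and $F^s$ are integrable, the theorem of Frobenius applies.
\end{proof}

\begin{lemma}\label{lem:rect}
Let $x(s)$ and $\xi(s')$, $s,s'\in[0,1]$, be paths in $\bd$ with disjoint images. Suppose that $(x(s),\xi(0))$ lies in one leaf of $\mc F^s$ and that $(x(0),\xi(s'))$ lies in one leaf of $\mc F^u$. Then $R(s,s')=(x(s),\xi(s'))$ maps each line $s'=\mathrm{const}$ into a leaf of $\mc F^s$, and each line $s=\mathrm{const}$ into a leaf of $\mc F^u$. If the two given paths in $\mc O$ are $C^1$ immersions, then so is $R$.
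\end{lemma}

\begin{proof}
On a plaque of $\mc G$, the foliations $\mc F^s$ and $\mc F^u$ are transverse and define $C^1$ product coordinates. Since $\xi$ is constant along $\mc F^s$ and $x$ is constant along $\mc F^u$, this product structure is the one induced from $\bd\times\bd$. This proves the lemma for small squares. In general, subdivide $[0,1]^2$ into small squares and treat them one at a time.
\end{proof}

\subsection{Closing Up the Fast Leaves}

Let $P(x,\xi)$ be the set consisting of $x$ and of all $\xi'$ for which $(x,\xi')$ lies in the $\mc F^u$ leaf of $(x,\xi)$. This leaf is a properly embedded copy of $\R^b$ in $\bd\setminus\{x\}$. Thus $P(x,\xi)$ is a topological $b$-sphere containing $x$ and $\xi$. By the flip, the $\mc F^s$ leaf of $(x,\xi)$ is $(P(\xi,x)\setminus\{\xi\})\times\{\xi\}$.

\begin{proposition}\label{prop:sphere}
For all $x\ne\xi$ we have $P(x,\xi)=P(\xi,x)$.
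\end{proposition}

\begin{proof}
By symmetry it suffices to show that every $x'\in P(\xi,x)\setminus\{x,\xi\}$ lies in $P(x,\xi)$. Join $x$ to $x'$ by a $C^1$ embedded arc $I$ in $P(\xi,x)\setminus\{\xi\}$. Let $U$ be the component of $P(x,\xi)\setminus I$ that contains $\xi$. By Lemma \ref{lem:rect}, $U\subset P(x',\xi)$.

Suppose that $b\ge2$. A compact subset of an arc is nowhere dense in a $b$-sphere, and by Alexander duality it does not separate the sphere. So $U$ is dense in $P(x,\xi)$, and therefore $P(x,\xi)\subset P(x',\xi)$. By invariance of domain the two spheres are equal. In particular $x'\in P(x,\xi)$.

Suppose that $b=1$. Then $U$ is an open arc, and each of its two ends converges to a point of $I\cap P(x,\xi)$. By Lemma \ref{lem:rect}, $I\times U$ is a $C^1$ immersed surface tangent to $G$. Hence $\omega$ has constant sign on it. Let $e\in I$ be the limit of one end of $U$. For every $y\in I\setminus\{e\}$ we have
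\[
[y,e;\xi,\xi']\to+\infty\quad\text{as $\xi'$ tends to this end.}
\]
By \eqref{eq:otal}, the sign of this cross ratio is determined by the direction from $y$ to $e$ in $I$ and the direction from $\xi$ to $\xi'$ in $U$. So all the points $y$ lie on one side of $e$, and the side is reversed for the other end of $U$. The two ends of $U$ therefore converge to the two endpoints of $I$. Again $x'\in P(x,\xi)$.
\end{proof}

From now on a \emph{sphere} is one of the sets $P(x,\xi)$. By definition, $P(x,\xi')=P(x,\xi)$ for every $\xi'\in P(x,\xi)\setminus\{x\}$. Together with Proposition \ref{prop:sphere}, this shows that a sphere is determined by any two of its points. This proves Theorem \ref{thm:structure}(1). It also shows that the leaves of $\mc G$ are the sets
\[
\Sigma^{(2)}=\{(x,\xi)\in\Sigma\times\Sigma: x\neq\xi\},\qquad\Sigma\text{ a sphere}.
\]
In particular, \emph{the flip preserves every leaf of $\mc G$}. We record three further consequences.

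First, each sphere $\Sigma$ is a $C^1$ manifold. Its charts are given by the leaves $\{x\}\times(\Sigma\setminus\{x\})$, and the transition maps are holonomies of $\mc F^s$. The inclusion $\Sigma^{(2)}\to\mc O$ is then $C^1$, and at $(x,\xi)$ we have $F^s=T_x\Sigma$ and $F^u=T_\xi\Sigma$.

Second, suppose that two points $(x_1,\xi_1),(x_2,\xi_2)$ of $\Sigma^{(2)}$ are close in $\mc O$. Then $(x_1,\xi_2)$ is close to both, and by \eqref{eq:plaque} and its stable analogue all three lie in one plaque of $\mc G$. So each leaf meets a small foliation box in at most one plaque. The set $\mc Y$ of spheres therefore has a $C^1$ atlas for which the projection $\pi:\mc O\to\mc Y$ is a $C^1$ submersion, and
\begin{equation}\label{eq:flip}
\pi\circ\sigma=\pi .
\end{equation}

Third, lying on a common sphere is a closed condition on triples of distinct points. To see this, flow backward until \eqref{eq:plaque} applies, and use the continuity of the plaques.

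\section{Levi Forms and Resonance}

\subsection{The Levi Form}

Let $H=F^u\oplus L$. This $C^1$ distribution is the $\omega$-orthogonal of $F^u$. Its annihilator $H^0$ consists of the covectors $\vartheta_z=\omega(\cdot,z)$ with $z\in F^u$. Given $\vartheta\in H^0$, extend it to a local $C^1$ section of $H^0$ and put
\[
B(\vartheta)=-d\vartheta|_H .
\]
This does not depend on the extension, and $B$ is a continuous invariant tensor. Since $H\cap E^s=L^s$, the restriction of $B$ to $L^s$ is the Levi form of the slow distribution on the stable leaves.

\begin{lemma}\label{lem:levi}
The kernel of $B(\vartheta)$ contains $E^u$. If $\psi_r$ is the local flow of a $C^1$ section $Z$ of $F^u$, then $\psi_r$ preserves $H$, and $\psi_r^*B(\vartheta)=B(\psi_r^*\vartheta)$.
\end{lemma}

\begin{proof}
Let $z\in F^u$, $e\in E^u$ and $e'\in H$. Flowing backward for time $t$ multiplies the product of their lengths by at most $C\la_t^+/\mu_t^-$, evaluated at the endpoint. Hence $B(\vartheta_z)(e,e')=0$.

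Let $\theta^1,\dots,\theta^b$ be a local $C^1$ frame of $H^0$. By what we just proved, the Lie derivative $\mc L_Z\theta^i=\iota_Zd\theta^i$ vanishes on $H$. So it is a combination of the $\theta^j$ with continuous coefficients. Integrating, we get $\psi_r^*\theta^i=\sum_j g^i_j\theta^j$ with continuous functions $g^i_j$. Thus $\psi_r$ preserves $H$.

The last claim needs some care, because $\psi_r$ is only $C^1$. Put $\Theta=\theta^1\wedge\dots\wedge\theta^b$. Let $\beta$ be a continuous section of $H^0$ whose distributional derivative $d\beta$ is continuous. Differentiating $\beta\wedge\Theta=0$ gives $d\beta\wedge\Theta=\beta\wedge d\Theta$. This applies to $\beta=\theta^j$. It also applies to $\beta=\psi_r^*\theta^i$, whose distributional derivative is $\psi_r^*d\theta^i$. Therefore
\[
\psi_r^*d\theta^i\wedge\Theta=\sum_jg^i_j\,\theta^j\wedge d\Theta=\sum_jg^i_j\,d\theta^j\wedge\Theta .
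\]
This says that $\psi_r^*d\theta^i=\sum_jg^i_j\,d\theta^j$ on $H$.
\end{proof}

\subsection{Three Points on a Sphere}

Fix a sphere $\Sigma$, and let $Y=T_\Sigma\mc Y$. At each point $(x,\xi)\in\Sigma^{(2)}$, the map $D\pi:L\to Y$ is an isomorphism. It carries $\omega|_L$ to a symplectic form $\Omega(x,\xi)$ on $Y$. We write $\omega_{x,\xi}$ for the nondegenerate pairing $T_x\Sigma\times T_\xi\Sigma\to\R$ given by $\omega$ on $F^s\times F^u$. From \eqref{eq:flip} and $\sigma^*\omega=-\omega$ we obtain
\begin{equation}\label{eq:sym}
\Omega(\xi,x)=-\Omega(x,\xi),\qquad \omega_{\xi,x}(z,z')=\omega_{x,\xi}(z',z).
\end{equation}

Let $Y_x=D\pi(E^u_{(x,\xi)})=D\pi(L^u_{(x,\xi)})$. This subspace does not depend on $\xi\in\Sigma\setminus\{x\}$, because the flows $\psi_r$ preserve the unstable leaves and satisfy $\pi\circ\psi_r=\pi$. It depends continuously on $x\in\Sigma$. By \eqref{eq:flip} we have $D\pi(L^s_{(x,\xi)})=Y_\xi$. Hence $Y=Y_x\oplus Y_\xi$ whenever $x\ne\xi$, and both summands are Lagrangian for $\Omega(x,\xi)$.

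\begin{lemma}\label{lem:affine}
For every $x\in\Sigma$ there is a linear map $N_x:T_x^*\Sigma\to\Lambda^2Y^*$, whose values have $Y_x$ in their kernel, with the following property. The map $\xi\mapsto\Omega(x,\xi)$ is $C^1$ on $\Sigma\setminus\{x\}$, and its derivative in the direction $z\in T_\xi\Sigma$ is $N_x(\omega_{x,\xi}(\cdot,z))$.
\end{lemma}

\begin{proof}
At $(x,\xi)$, restriction to $F^s$ identifies $H^0$ with $T_x^*\Sigma$, and $D\pi$ identifies $H/F^u$ with $Y$. By Lemma \ref{lem:levi}, $B$ thus defines a linear map $T_x^*\Sigma\to\Lambda^2Y^*$ whose values have $Y_x$ in their kernel. The flows $\psi_r$ preserve $\Sigma^{(2)}$ and fix the coordinate $x$, so they respect both identifications. By Lemma \ref{lem:levi} again, the linear map does not depend on $\xi$. We call it $N_x$.

Write $\omega=\omega_L+\omega_G$, where $\omega_L$ has kernel $G$ and $\omega_G$ has kernel $L$. Both forms are $C^1$. Let $Z$ be a $C^1$ section of $F^u$, with flow $\psi_r$. At a point $p\in\Sigma^{(2)}$, the form $\psi_r^*\omega_L$ is the pullback of $\Omega(\psi_rp)$ by $D_p\pi$. So the derivative of $\Omega$ along $Z$ corresponds to $\mc L_Z\omega_L=\iota_Zd\omega_L$. For $C^1$ sections $e_1,e_2$ of $L$, the equation $d\omega=0$ gives
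\[
d\omega_L(Z,e_1,e_2)=-d\omega_G(Z,e_1,e_2)=\omega([e_1,e_2],Z)=B(\vartheta_Z)(e_1,e_2).
\]
This is the asserted formula, and its right side is continuous.
\end{proof}

In particular, $\Omega(x,y)-\Omega(x,\xi)$ always has $Y_x$ in its kernel. The next proposition uses this fact at each of three points. For distinct $x,\xi,y\in\Sigma$, the space $Y_y$ is transverse to both $Y_x$ and $Y_\xi$. So it is the graph of an isomorphism $h_{x,\xi}(y):Y_\xi\to Y_x$, and
\begin{equation}\label{eq:inverse}
h_{\xi,x}(y)=h_{x,\xi}(y)^{-1}.
\end{equation}

\begin{proposition}\label{prop:three}
For distinct $x,\xi,y\in\Sigma$ and $e,e'\in Y_\xi$,
\[
\bigl(\Omega(x,y)-\Omega(x,\xi)\bigr)(e,e')=-2\,\Omega(x,\xi)\bigl(h_{x,\xi}(y)e,\,e'\bigr).
\]
In particular, $\Omega(x,y)-\Omega(x,\xi)$ is nondegenerate on $Y/Y_x$.
\end{proposition}

\begin{proof}
Put $h=h_{x,\xi}(y)$ and
\[
A=\Omega(x,\xi),\qquad N=\Omega(x,y)-\Omega(x,\xi),\qquad N'=\Omega(\xi,y)-\Omega(\xi,x).
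\]
The kernel of $N$ contains $Y_x$, and the kernel of $N'$ contains $Y_\xi$. By \eqref{eq:sym},
\[
\Omega(y,\xi)-\Omega(y,x)=2A+N-N',
\]
and the kernel of this form contains $Y_y$. Evaluate it on $e+he\in Y_y$ and $e'$. The terms $A(e,e')$, $N(he,e')$ and $N'(e+he,e')$ vanish. What remains is $2A(he,e')+N(e,e')=0$. The last statement follows because $h$ is invertible and $A$ pairs $Y_x$ with $Y_\xi$ nondegenerately.
\end{proof}

\begin{corollary}\label{cor:chart}
The map $N_x$ is injective. For $\xi\in\Sigma\setminus\{x\}$, the equation
\[
N_x\bigl(u_x(\xi,y)\bigr)=\Omega(x,y)-\Omega(x,\xi)
\]
defines a $C^1$ diffeomorphism $u_x(\xi,\cdot):\Sigma\setminus\{x\}\to T_x^*\Sigma$, whose derivative at $y$ is $z\mapsto\omega_{x,y}(\cdot,z)$. Moreover:
\begin{enumerate}
\item $N_x(u)$ is nondegenerate on $Y/Y_x$ for every $u\ne0$;
\item $h_{x,\xi}(y)$ is an injective linear function of $u_x(\xi,y)$.
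\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{lem:affine}, the map $y\mapsto\Omega(x,y)-\Omega(x,\xi)$ takes values in the image of $N_x$, which has dimension at most $b$. By Proposition \ref{prop:three}, this map is injective on the $b$-manifold $\Sigma\setminus\{x\}$. So the image of $N_x$ has dimension $b$, and $N_x$ is injective. Hence $u_x(\xi,\cdot)$ is well defined and injective, and it has the stated invertible derivative. Proposition \ref{prop:three} gives (2).

As $y\to x$ we have $Y_y\to Y_x$, so $h_{x,\xi}(y)\to\infty$. By (2), the map $u_x(\xi,\cdot)$ is proper. It is also open, so it is surjective. Now (1) follows from Proposition \ref{prop:three}.
\end{proof}

We can now compute the cross ratio along the straight lines of this chart.

\begin{lemma}\label{lem:circle}
Let $u\in T_x^*\Sigma$ be nonzero, and define $y_s$ for $s\in\R$ by $u_x(\xi,y_s)=su$. There is $c>0$ such that $[x,\xi;y_1,y_s]=-c\log s$ for all $s>0$.
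\end{lemma}

\begin{proof}
Fix $s'\in\R$. For $s\ne s'$ we have $u_x(y_{s'},y_s)=(s-s')u$. By Corollary \ref{cor:chart}(2), $h_{x,y_{s'}}(y_s)$ is $s-s'$ times a fixed isomorphism. By \eqref{eq:inverse} and Corollary \ref{cor:chart}(2) again, there is a covector $u'$ at $y_{s'}$ such that
\[
u_{y_{s'}}(x,y_s)=\frac{u'}{s-s'} .
\]
Differentiate in $s$ and evaluate on $\dot y_{s'}$. This gives
\[
\omega_{y_{s'},y_s}(\dot y_{s'},\dot y_s)=\frac{k(s')}{(s-s')^2},\qquad k(s')=-u'(\dot y_{s'}).
\]
By \eqref{eq:sym} the left side is symmetric in $s$ and $s'$. So $k$ is constant.

Now let $s>0$. Apply \eqref{eq:otal} with the first point running from $y_{-R}$ to $y_0=\xi$, and the second running from $y_1$ to $y_s$. As $R\to\infty$, the point $y_{-R}$ tends to $x$ and the integral tends to $k\log s$. So the formula holds with $c=\mp k/2$. Finally $c>0$, because the cross ratio tends to $+\infty$ as $s\to0$.
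\end{proof}

\subsection{Resonance of the Exponents}

We can now finish the proof of the Structure Theorem.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
The equivalence is Proposition \ref{prop:C1}, and (1) was proved in Section \ref{sec:spheres}.

Let $v\in S\til M$ have endpoints $x=v^-$ and $\xi=v^+$, and let $\Sigma$ be the sphere through them. For $y\in\Sigma\setminus\{x,\xi\}$, define $z(v,y)\in F^u_v$ by $\omega_{x,\xi}(\cdot,z(v,y))=u_x(\xi,y)$. By Corollary \ref{cor:chart}, this is a bijection onto $F^u_v\setminus\{0\}$. It is $\Gamma$-equivariant, and $z(\varphi_tv,y)=D\varphi_t\,z(v,y)$. It is continuous in $(v,y)$, because $B$ is continuous and injective and $\pi$ is $C^1$.

The pairs $(v,y)$ with $y\in\Sigma$ and $\tau(v,y)=0$ form a compact set modulo $\Gamma$. Hence there is $C_0$ such that
\begin{equation}\label{eq:unit}
C_0^{-1}\le|z(v,y)|\le C_0\qquad\text{whenever }\tau(v,y)=0 .
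\end{equation}
Fix a nonzero $z\in F^u_v$, and let $y_s$ correspond to $sz$. By Lemma \ref{lem:circle} and \eqref{eq:tau}, there is $c=c(z)>0$ with
\[
\tau(\varphi_tv,y_s)=\tau(v,y_1)-c\log s-t .
\]
Given $t\in\R$, choose $s$ so that this vanishes. Then \eqref{eq:unit} shows that $e^{(\tau(v,y_1)-t)/c}\,|D\varphi_tz|$ lies between $C_0^{-1}$ and $C_0$. Comparing with $t=0$, we obtain
\begin{equation}\label{eq:rate}
C_0^{-2}\,e^{t/c(z)}|z|\le|D\varphi_tz|\le C_0^2\,e^{t/c(z)}|z|\qquad\text{for all }t\in\R .
\end{equation}

Suppose that $c(z_1)\ne c(z_2)$ for two vectors in $F^u_v$. Then $z_1+z_2$ has different exponential rates as $t\to+\infty$ and as $t\to-\infty$, contrary to \eqref{eq:rate}. So $c$ is a function of $v$ alone. By \eqref{eq:rate}, $1/c$ is the uniform limit of the continuous functions $t^{-1}\log\mu_t^+$, and it is flow invariant. Since the flow is topologically transitive, $c$ is constant. Putting $2\chi=1/c$, we get the first estimate in (2).

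By Corollary \ref{cor:chart}(1), the form $B_z=B(\vartheta_z)|_{L^s}$ is nondegenerate for every nonzero $z\in F^u$. By compactness, $|\det B_z|$ is uniformly comparable to $|z|^a$. Invariance of $B$ gives
\[
|\det B_{D\varphi_tz}|\cdot\bigl|\det(D\varphi_t|_{L^s})\bigr|^2=|\det B_z| .
\]
So $|\det(D\varphi_t|_{L^s})|$ is uniformly comparable to $e^{-a\chi t}$. The second estimate in (2) follows by duality.

By (2), the sum of the positive Lyapunov exponents equals $(a+2b)\chi$ for every invariant probability measure. By Ruelle's inequality, no such measure has entropy greater than this number. By Pesin's formula, the Liouville measure attains it. This proves (3).
\end{proof}

\section{Application: Global Rigidity}

It remains to show that each of the hypotheses (a)--(c) of Theorem \ref{thm:main} implies bunching. In this section the splitting is only assumed to be dominated.

\subsection{Absence of First Integrals}

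The next lemma needs no regularity of $L^u$. It is a variant of an argument in \cite{CNS18}, which combines the holonomy invariance of slow distributions \cite{FK} with Foulon's use of north--south dynamics \cite{Foulon}.

\begin{lemma}\label{lem:integral}
Let $v\in S\til M$. If $\zeta$ is a $C^1$ function on $W^u(v)$ and $d\zeta$ vanishes on $L^u$, then $\zeta$ is constant.
\end{lemma}

\begin{proof}
Put $x=v^-$, and regard $\zeta$ also as a function on $\bd\setminus\{x\}$.

\emph{Step 1.} Let $\gamma:[0,1]\to S\til M$ be a $C^1$ immersed curve tangent to $L^u$, in any unstable leaf, with $\gamma(s)^+\ne x$ for all $s$. We claim that $\zeta(\gamma(s)^+)$ is constant.

Let $\bar\gamma(s)\in W^u(v)$ be the vector with forward endpoint $\gamma(s)^+$. There is a continuous function $r$ such that $d(\varphi_t\gamma(s),\varphi_{t+r(s)}\bar\gamma(s))\to0$ uniformly as $t\to+\infty$. Choose $\kappa<1$ and $\delta>0$ such that $\la_T^+(w)\le\kappa\,\mu_T^-(w')$ whenever $d(w,w')<\delta$. Fix $\delta'$ much smaller than $\delta$.

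For $t=kT$ large, cut $[0,1]$ into intervals $[s_1,s_2]$ on which $\varphi_t\gamma$ has length between $\delta'$ and $2\delta'$. The points $\varphi_t\bar\gamma(s_1)$ and $\varphi_t\bar\gamma(s_2)$ are joined in their unstable leaf by a path of length at most $C\delta'$. Let $\beta\subset W^u(v)$ be the preimage of this path under $\varphi_t$. Since $d\zeta$ vanishes on $L^u$ and $\gamma$ is tangent to $L^u$,
\[
|\zeta(\bar\gamma(s_2))-\zeta(\bar\gamma(s_1))|\le C\delta'\max_\beta\frac1{\mu_t^-},\qquad
\delta'\le C(s_2-s_1)\max_{\gamma([s_1,s_2])}\la_t^+ .
\]
Apart from a bounded initial segment and a bounded time shift, the orbits of points of $\beta$ stay $\delta$-close to those of points of $\gamma([s_1,s_2])$ until time $t$. By submultiplicativity, the product of the two maxima is at most $C\kappa^k$. Summing over the intervals gives $|\zeta(\bar\gamma(1))-\zeta(\bar\gamma(0))|\le C\kappa^k$. Letting $k\to\infty$, and applying the same argument to subarcs, proves the claim.

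\emph{Step 2.} Let $y,\xi\in\bd\setminus\{x\}$ be distinct, and choose $w$ with $w^-=\xi$ and $w^+=y$. By Peano's theorem, $\varphi_{-t}w$ is the midpoint of an embedded $C^1$ arc tangent to $L^u$, whose ends lie at a distance from $\varphi_{-t}w$ that is bounded below independently of $t$. Push this arc forward by $\varphi_t$. At least one of its two halves contains no vector with forward endpoint $x$, so Step 1 applies to that half. As $t\to\infty$, its far end leaves every compact subset of $W^u(w)$, so the forward endpoint of the far end tends to $\xi$. By continuity, $\zeta(y)=\zeta(\xi)$.
\end{proof}

For an ergodic invariant measure, let $\chi_1\le\dots\le\chi_{a+b}$ be its positive Lyapunov exponents. The first $a$ of them belong to $L^u$.

\begin{proposition}\label{prop:lower}
Suppose that $L^u$ is $C^1$ along unstable leaves. Then $a\ge2$, and $\chi_{a+1}\ge2\chi_1$ for every ergodic invariant measure.
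\end{proposition}

\begin{proof}
Let $v$ be a lift of a periodic vector. The return map $f$ is a diffeomorphism of $W^u(v)$ that fixes $v$ and preserves the splitting, and $f^{-k}$ contracts compact sets to $v$.

Suppose that $a=1$. Then $L^u$ is tangent to a $C^1$ foliation of $W^u(v)$. Near $v$, projection along this foliation is a $C^1$ map to $W^{uu}(v)\cong\R^b$ that commutes with $f^{-1}$. By equivariance it extends to all of $W^u(v)$. Its coordinates contradict Lemma \ref{lem:integral}.

Next let $\ell$ be the least modulus of an eigenvalue of $D_vf$ on $L^u$, and let $m$ be an eigenvalue on $F^u$. We claim that $|m|\ge\ell^2$. Suppose not, and choose $\ell'<\ell$ with $|m|<\ell'^2$. Take a nonzero complex covector $\eta$ at $v$ that vanishes on $L^u$ and satisfies $\eta\circ D_vf=m\eta$. Let $\zeta_0$ be a smooth function with $\zeta_0(v)=0$ and $d_v\zeta_0=\eta$.

The function $m\,\zeta_0\circ f^{-1}-\zeta_0$ vanishes to second order at $v$. On compact sets, both $d(f^{-k}(\cdot),v)$ and $\|Df^{-k}\|$ are $O(\ell'^{-k})$. Therefore $\zeta=\lim_k m^k\,\zeta_0\circ f^{-k}$ converges in $C^1$ on compact sets, and $d_v\zeta=\eta\ne0$. Since $L^u$ is $C^1$, the restriction of $d\zeta_0$ to $L^u$ is $O(d(\cdot,v))$. So for $e\in L^u$,
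\[
|d\zeta(e)|=\lim_k|m|^k\,|d\zeta_0(Df^{-k}e)|\le C\lim_k|m|^k\ell'^{-2k}=0 .
\]
This contradicts Lemma \ref{lem:integral}, applied to the real and imaginary parts of $\zeta$.

Thus $\chi_{a+1}\ge2\chi_1$ on closed orbits. The exponents of any ergodic measure are approximated by those of closed orbits \cite[Theorem 1.4]{Kalinin}, so the inequality holds in general.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{reptheorem}{thm:main}
Suppose that $E^u=\slow\oplus\fast$ is dominated, that $\slow$ is uniformly $C^1$ along unstable leaves, and that one of \textup{(a)--(d)} holds. Then $M$ is locally symmetric, of nonconstant curvature.
\end{reptheorem}

\begin{proof}
We first reduce to case (d).

In case (c), Proposition \ref{prop:lower} excludes $a=1$. So $b=1$, and then $\mu_T^+=\mu_T^-$ and \eqref{eq:bunch} holds.

In case (a), let $n=\dim M$. The restriction of $E^u$ to a fiber of $SM\to M$ is isomorphic to $TS^{n-1}$. This bundle has no proper nonzero subbundle when $n$ is odd. When $n\equiv2\pmod4$, all such subbundles have rank or corank one \cite[Theorem 27.18]{Steenrod}. For $n=4$ we have $a+b=3$. So case (a) reduces to case (c).

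In case (b), comparison of Jacobi fields gives $1\le\chi_1$ and $\chi_{a+b}<3$ for every ergodic measure. By Proposition \ref{prop:lower},
\[
\chi_{a+b}<3\chi_1\le\chi_{a+1}+\chi_1 .
\]
So the continuous subadditive cocycle $\log\bigl(\mu_t^+/(\mu_t^-\la_t^-)\bigr)$ has negative growth rate for every ergodic measure. By \cite{Schreiber}, it is negative everywhere for large $t$. This is \eqref{eq:bunch}.

In all cases the splitting is bunched, and by Theorem \ref{thm:structure} the Liouville measure has maximal entropy. We have $\dim M=a+b+1\ge3$, and the curvature is not constant, since there is a dominated splitting. By Theorem \ref{thm:katok}, $M$ is locally symmetric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
A $C^2$ small change of the metric is a $C^1$ small change of the geodesic flow, so the dominated splitting persists. After rescaling, nearby metrics satisfy (b). One implication therefore follows from Theorem \ref{thm:main} and Mostow rigidity. The other holds because the splitting of a locally symmetric metric is smooth.
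\end{proof}

\section{Nonalgebraic Flows with Smooth Slow Distribution}

The proof of Theorem \ref{thm:structure} uses the contact form and the flip to tie the stable side to the unstable side. A general flow can be perturbed on the stable side alone.

\begin{reptheorem}{thm:example}
Let $M$ be complex, quaternionic or octonionic hyperbolic. There are $C^\infty$ Anosov flows, arbitrarily $C^\infty$ close to the geodesic flow, whose slow unstable distribution is uniformly $C^\infty$ and bracket generating along unstable leaves, and which are not $C^1$ orbit equivalent to any volume preserving flow.
\end{reptheorem}

\begin{proof}
All the invariant bundles of the geodesic flow are smooth. The map $v\mapsto v^+$ is a smooth submersion from $S\til M$ onto $\bd$, and its fibers are the weak stable leaves. The bundle $D=L^u\oplus E^s\oplus\R X$ is the preimage of the standard bracket generating distribution on $\bd$.

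Choose a smooth section $V$ of $E^s$ that vanishes along a closed orbit $\gamma$ and satisfies $\int_\gamma\operatorname{div}V\ne0$. For example, in a small chart adapted to the stable foliation, take a nonnegative bump function times the radial field of the stable coordinates centered on $\gamma$. For small $\epsilon\ne0$, the field $X+\epsilon V$ generates an Anosov flow, with a dominated splitting $E^u_\epsilon=L^u_\epsilon\oplus F^u_\epsilon$ close to the original one.

The lifted flow preserves each fiber of $v\mapsto v^+$, so it preserves $D$. Hence $D\cap E^u_\epsilon$ is a continuous invariant complement to $F^u_\epsilon$. By domination it equals $L^u_\epsilon$. Thus $L^u_\epsilon$ is the intersection of a fixed smooth distribution with the tangent spaces of the new unstable leaves. It is therefore uniformly $C^\infty$ along them, and its leafwise derivatives converge to those of $L^u$ as $\epsilon\to0$. The map $v\mapsto v^+$ identifies it locally with the standard distribution on $\bd$, so it is bracket generating.

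The curve $\gamma$ remains a closed orbit. Its Poincar\'e map now has determinant of modulus $\exp(\epsilon\int_\gamma\operatorname{div}V)\ne1$. This number is invariant under $C^1$ orbit equivalence, and it equals $1$ for volume preserving flows.
\end{proof}

\begin{remark}
In the complex hyperbolic case one can keep both slow distributions smooth. There $L^s$ is a contact structure on each stable leaf. Take $V$ to be the leafwise contact field whose Hamiltonian is a bump function times the Hamiltonian of the Heisenberg dilation centered on $\gamma$. Then $X+\epsilon V$ preserves the stable foliation and $L^s$, and the proof above is unchanged.
\end{remark}

\end{document}
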